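# Automorphisms of hyperbolic groups have asymptotically periodic dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every word-hyperbolic group $\Gamma$ there is an integer $q\ge1$ such that, for every automorphism $\alpha$ and every point $X$ of $\Gamma\cup\partial\Gamma$, the sequence $\alpha^{qn}(X)$ converges. This proves a conjecture of Levitt and Lustig, with no hypothesis on ends or torsion. We also show that the convergence need not be locally uniform away from the fixed points, even in a free group.

## Introduction and statement of results

Let $\Gamma$ be a hyperbolic group and $\overline\Gamma=\Gamma\cup\partial\Gamma$. An automorphism $\alpha$ extends to a homeomorphism of this compact space, which we still call $\alpha$. Inner automorphisms are easy to iterate: conjugation by $u$ either has finite order, or pushes every boundary point other than $u^{-\infty}$ towards $u^{+\infty}$. For surface groups, Nielsen's theory shows that every automorphism has a power under which all orbits on the circle at infinity converge.

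Following Levitt and Lustig [LL], we say that $\alpha$ has *asymptotically periodic dynamics* if all orbits of some power of $\alpha$ converge in $\overline\Gamma$. Their main theorem is that this always holds when $\Gamma$ is free. For virtually torsion-free $\Gamma$, they bounded the periods, treated the orbits of points of $\Gamma$, and obtained the full statement if $\Gamma$ is one-ended or $\alpha$ grows polynomially [LL, Theorem II]. They conjectured that it holds for every hyperbolic group, with a power independent of $\alpha$. We prove this.

**Theorem I.** *Let $\Gamma$ be a hyperbolic group. There exists $q\ge1$ such that, for every $\alpha\in\operatorname{Aut}(\Gamma)$ and every $X\in\overline\Gamma$, the sequence $\alpha^{qn}(X)$ converges as $n\to+\infty$.*

Two cases were left open in [LL]. One is that of exponentially growing automorphisms of groups with infinitely many ends, such as free products of surface groups and free groups. The other is that of groups which are not virtually torsion-free. Such groups exist by [KW] and the recently announced construction [OA] of a hyperbolic group which is not residually finite. For them, even the bound on periods of elements of $\Gamma$ appears to be new; the recent aperiodicity theorems of Guerch [Gu] concern torsion-free groups.

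It is asked in [LL, §11] whether, for a free group, the convergence is locally uniform and the limit locally constant on the complement of the fixed set. Both questions have a negative answer.

**Theorem II.** *There exist $\alpha\in\operatorname{Aut}(F_4)$ and a non-periodic point $X\in\partial F_4$ such that, for every $q$ as in Theorem I, the map $\lim_n\alpha^{qn}:\partial F_4\to\partial F_4$ is discontinuous at $X$.*

The general plan comes from [LL]: we realize $\alpha$ on an invariant tree and argue by induction on point stabilizers. Section 2 shows that it suffices to work on $\partial\Gamma$. Section 3 treats invariant simplicial trees with arbitrary quasiconvex edge groups.

Sections 4–6 treat free products, where $\alpha$ may act on an $\mathbb R$-tree as an expanding homothety with centre $Q$. The difficulty lies with the boundary points which do not move away from $Q$ in this tree. We show that, apart from the boundary of $\operatorname{Stab}Q$, they form finitely many $\operatorname{Stab}Q$-orbits (Theorem 6.1). For free groups, a weaker statement is obtained in [LL, §§5–8] by comparing train tracks for $\alpha$ and $\alpha^{-1}$, and for free actions of free groups the finiteness follows from [CH]. Our argument uses a single train track, which need not be locally finite.

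Theorem I is proved in Section 7, where torsion is handled by a tree of cylinders. Theorem II is proved in Section 8.

## 1. Preliminaries

### 1.a. The boundary

We use standard facts about hyperbolic groups [BrH, III.H and III.Γ]. Finite subgroups of $\Gamma$ have bounded order; let $m=m(\Gamma)$ be the maximum. A subgroup is finite, two-ended or non-elementary, according as its limit set has $0$, $2$ or infinitely many points. A subgroup fixing three boundary points is finite. If $\Gamma$ is non-elementary, nonempty open subsets of $\partial\Gamma$ are uncountable. A quasiconvex subgroup $P$ is hyperbolic, and $\partial P\subset\partial\Gamma$. Centralizers of finite sets, and finite intersections of quasiconvex subgroups, are quasiconvex.

The *convergence property* says that, if $g_n\to a$ and $g_n^{-1}\to b$ with $a,b\in\partial\Gamma$, then $g_nY_n\to a$ for any $Y_n\in\partial\Gamma$ staying away from $b$.

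The next lemma is known (see [LL0, §4]). We write $(\cdot|\cdot)$ for the Gromov product.

**Lemma 1.1.** *Let $X\in\partial\Gamma$ be fixed by $\alpha$ and not in the limit set of $\operatorname{Fix}\alpha$. For $\beta=\alpha$ or $\beta=\alpha^{-1}$, we have $\beta^nY\to X$ for all $Y\in\partial\Gamma$ near $X$, and $\beta^{-n}Y\not\to X$ for all $Y\ne X$.*

*Proof.* Let $(g_i)$ be a geodesic ray from $1$ to $X$. If $g_i^{-1}\alpha(g_i)=g_j^{-1}\alpha(g_j)$, then $g_ig_j^{-1}\in\operatorname{Fix}\alpha$. For given $j$ this happens for only finitely many $i$, so $d(g_i,\alpha(g_i))\to\infty$. Now $\alpha(g_i)$ is uniformly close to some $g_{\phi(i)}$. The sequence $\phi(i)-i$ has bounded increments, so it tends to $+\infty$ or to $-\infty$. Since $\alpha$ coarsely preserves centres of triangles, $(Y|X)=i+O(1)$ implies $(\alpha Y|X)=\phi(i)+O(1)$. Hence $(\beta Y|X)-(Y|X)\to+\infty$ as $Y\to X$, for one of the two choices of $\beta$. ∎

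### 1.b. Mapping tori and limit sets

A *mapping torus* of $\Gamma$ is a group $M=\Gamma\rtimes\mathbb Z$. The *level* of an element is its image in $\mathbb Z$. Conjugation gives an action of $M$ on $\partial\Gamma$ extending that of $\Gamma$. Two elements of nonzero level are *commensurable* if they have a common nontrivial power. They then have the same periodic points in any $M$-set.

We say that $M$ *has* $\mathrm{AP}_q$ if $t^{qn}X$ converges for all $t\in M$ and $X\in\partial\Gamma$. We say that $\Gamma$ has $\mathrm{AP}_q$ if all its mapping tori do, and that $\Gamma$ has AP if this holds for some $q$. Elementary groups have AP. For $t\in\Gamma$, the sequence $t^{m!\,n}X$ always converges.

If the set of limit points of an orbit of a homeomorphism $h$ of a compact metric space is finite, it is a periodic orbit. The corresponding orbit of $h^q$ then converges as soon as $h^q$ fixes these points [LL, Lemma 1.2].

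If $s,t\in M$ have the same level, the elements
$$w_n=t^ns^{-n}\in\Gamma$$
form the orbit of $1$ under the bijection $\varphi(g)=tgs^{-1}$. They are therefore either distinct or periodic. In particular:

$$\text{if all } w_n \text{ lie in a finite subgroup of }\Gamma,\text{ then } s^{m!}=t^{m!}.\tag{1}$$

### 1.c. Simplicial trees

Let $\Gamma$ act on a simplicial tree $T$ minimally, nontrivially, without inversion, and with quasiconvex edge stabilizers. Fix a vertex $o$. For an oriented edge $e$, let $T_e$ be the half-tree into which $e$ points, and let $U_e\subset\overline\Gamma$ be the closure of $\{g: go\in T_e\}$.

We recall the standard description of $\partial\Gamma$ (see [Bo, §1]). Vertex stabilizers are quasiconvex, and $U_e\cap U_{\bar e}=\partial\Gamma_e$. For $X\in\partial\Gamma$, the vertices and edges whose stabilizer has $X$ in its boundary form a subtree $T_X$. The points for which this subtree is empty are identified with the ends of $T$, and $g_n$ tends to such a point if and only if $g_no$ tends to the corresponding end. In this case we let $T_X$ be that end. We have $X\in U_e$ whenever $T_X$ meets $T_e$ or is an end of $T_e$. If the action extends to $M$, then $T_{tX}=tT_X$.

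**Lemma 1.2.**

1. *There is $N$ such that each point of $\partial\Gamma$ lies in $\partial\Gamma_e$ for fewer than $N$ edges $e$. Hence the subtrees $T_X$ are finite, and a segment with $N$ edges has finite stabilizer.*
2. *If $e_n$ are distinct edges pointing away from $o$, the diameter of $U_{e_n}$ in $\overline\Gamma$ tends to $0$.*

*Proof.* Extend $g\mapsto go$ equivariantly to a Cayley graph. Let $W_e$ be the union of the edges whose image crosses $e$. It consists of finitely many $\Gamma_e$-orbits of edges, so the $W_e$ are uniformly quasiconvex. A ball of given radius meets a bounded number of them. A geodesic ray to a point of $\partial\Gamma_e$ eventually stays uniformly close to $W_e$, and the first assertion follows. For the second, $d(1,W_{e_n})\to\infty$, and every geodesic from $1$ to an element of $U_{e_n}\cap\Gamma$ meets $W_{e_n}$. ∎

### 1.d. Free products

Let $G=A_1*\dots*A_k*F_r$ be finitely generated, with the $A_i$ nontrivial. Let $\mathcal F$ be the set of conjugates of the $A_i$, and assume that the *Kurosh rank* $\kappa=k+r$ is at least $2$. We quote two theorems.

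**Theorem 1.3** ([CT], [FM], extending [BH]). *Let $\alpha\in\operatorname{Aut}(G)$ preserve $\mathcal F$. There exist a metric simplicial tree $T$ with a minimal nontrivial $G$-action, a map $f:T\to T$ and a number $\lambda\ge1$ such that:*

- *edge stabilizers are trivial, the groups of $\mathcal F$ fix vertices, and $\alpha$ permutes the nontrivial vertex stabilizers;*
- *$f(gx)=\alpha(g)f(x)$, and $f$ sends vertices to vertices;*
- *the restriction of $f^n$ to any edge multiplies all distances by $\lambda^n$.*

*If $\lambda=1$, then $f$ is an isometry.*

This is the existence of train tracks for irreducible automorphisms, applied relative to a maximal proper $\alpha$-invariant free factor system containing $\mathcal F$.

**Theorem 1.4** ([Ho, §4.1], extending [GaL]). *Let $G$ act minimally and nontrivially on an $\mathbb R$-tree with trivial arc stabilizers, each group of $\mathcal F$ fixing a point. Let $\kappa(x)$ be the Kurosh rank of $\operatorname{Stab}x$, and $\delta(x)$ the number of $\operatorname{Stab}x$-orbits of directions at $x$. Then, summing nonnegative terms over all orbits of points,*
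$$\sum\bigl(2\kappa(x)+\delta(x)-2\bigr)\le2\kappa-2 .$$

Thus each point stabilizer is a free product of fewer than $\kappa$ groups, each infinite cyclic or in $\mathcal F$. Moreover $\delta(x)\le2\kappa$, and there are at most $2\kappa$ orbits of points with nontrivial stabilizer. If the tree is simplicial and has no unnecessary vertex of valence two, there are at most $6\kappa$ orbits of oriented edges.

## 2. From the boundary to the group

**Lemma 2.1.** *Suppose that $M$ has $\mathrm{AP}_q$. Let $s,t\in M$ have the same level, and let $w_n=t^ns^{-n}$.*

1. *If the $w_n$ are not distinct, then $s^{q\,m!}=t^{q\,m!}$.*
2. *If they are distinct, then $w_{qn}$ converges to a point of $\partial\Gamma$.*

*Proof.* Replace $s,t$ by their $q$-th powers. All orbits of $s^{\pm1}$ and $t^{\pm1}$ in $\partial\Gamma$ now converge, so periodic points are fixed.

• In the first case $s^p=t^p$ for some $p\ge1$. Let $F$ be the centralizer of this element in $\Gamma$. It contains the $w_n$ and is normalized by $t$. The points of its limit set $\Lambda$ are fixed by $s^p=t^p$, hence by $s$ and $t$. So the $w_n$ belong to the subgroup $F_0\subset F$ fixing $\Lambda$ pointwise.

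If $F_0$ is finite, we apply (1). Otherwise $\Lambda$ has two points, and there is an epimorphism $\tau:F_0\to\mathbb Z$ with finite kernel. It is invariant under conjugation by $t$, because $t$ fixes both points of $\Lambda$. From $w_{n+1}=(tw_nt^{-1})w_1$ we get $\tau(w_n)=n\tau(w_1)$. Since $w_p=1$, all $w_n$ lie in $\ker\tau$, and (1) applies again.

• In the second case $\Gamma$ is infinite, and we claim that $s$ has two fixed points in $\partial\Gamma$. The limit of any orbit gives one, say $X$. If the centralizer of $s$ in $\Gamma$ is infinite, its limit set gives two. If it is finite, Lemma 1.1 gives an orbit of $s$ or $s^{-1}$ whose limit is not $X$. This proves the claim.

Let $Y_1\ne Y_2$ be fixed by $s$. Then $w_nY_i=t^nY_i$ converges to a fixed point $Y_i'$ of $t$. Suppose $w_n\to a$ and $w_n^{-1}\to b$ along a subsequence. Some $Y_i$ differs from $b$, and then $a=Y_i'$ by the convergence property. So the limit points of $(w_n)$ lie in $\{Y'_1,Y'_2\}$. They are fixed by the extension of $\varphi$ to $\overline\Gamma$, which agrees with $t$ on $\partial\Gamma$. Therefore $w_n$ converges. ∎

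**Corollary 2.2.** *If $\Gamma$ has $\mathrm{AP}_q$, then $\alpha^{q\,m!\,n}(X)$ converges for all $\alpha\in\operatorname{Aut}(\Gamma)$ and $X\in\overline\Gamma$.*

*Proof.* Let $t$ act on $\Gamma$ as $\alpha$. For $g\in\Gamma$ we have $\alpha^n(g)=t^ns^{-n}g$, with $s=gtg^{-1}$. ∎

**Corollary 2.3.** *Let $P\subset\Gamma$ be a quasiconvex subgroup with $\mathrm{AP}_q$, normalized by $t\in M\setminus\Gamma$, and let $s\in Pt$. If $X\in\partial\Gamma$ and $s^nX\to Y\notin\partial P$, then $t^{q\,m!\,n}X$ converges to $Y$ or to a point of $\partial P$.*

*Proof.* Apply Lemma 2.1 in $P\rtimes\langle t\rangle$, and write $t^nX=w_ns^nX$. In the second case of that lemma, use the convergence property: the $w_n^{-1}$ accumulate only on $\partial P$. ∎

## 3. The simplicial case

Let $M$ act on a tree $T$, the action of $\Gamma$ being as in §1.c. Assume that $M$ preserves each $\Gamma$-orbit of oriented edges. The stabilizers $M_v$ and $M_e$ are then mapping tori of $\Gamma_v$ and $\Gamma_e$. Let $N$ be as in Lemma 1.2.

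**Theorem 3.1.** *Suppose that, for some $q$:*

(a) *every $M_v$ has $\mathrm{AP}_q$;*

(b) *if $z\in M\setminus\Gamma$ fixes a segment $\sigma$ with $N$ edges, then $z$ is commensurable with an element of level $q$ fixing a vertex of $\sigma$.*

*Then $M$ has $\mathrm{AP}_{q'}$, where $q'$ depends only on $q$, $N$, $m$.*

Condition (b) serves to prevent periods from increasing indefinitely along a ray of $T$.

**Lemma 3.2.** *There is $R=R(q,N,m)$ such that, if $t\in M\setminus\Gamma$ fixes a vertex $v_0$, then $t^R$ fixes every $t$-periodic vertex.*

*Proof.* Let $r=q\,m!\,N!$. We first show that, if $s\in M_v$ and $e$ is an $s$-periodic edge at $v$, then $s^re=e$.

If $\Gamma_e$ is finite, choose $s'\in M_e$ with the same level as $s$. Infinitely many of the $s^ns'^{-n}$ lie in $\Gamma_e$, so $s^r=s'^r$ by Lemma 2.1 applied in $M_v$. If $\Gamma_e$ is infinite, choose $Y\in\partial\Gamma_e$. The limit of $s^{qn}Y$ lies in $\partial\Gamma_{e'}$ for every $e'$ in the $s^q$-orbit of $e$, so this orbit has fewer than $N$ elements. In both cases $s^re=e$.

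It follows by iteration that $s^{r^k}$ fixes every $s$-periodic vertex at most $k$ edges away from $v$.

Now let $t$ have level $l$, let $v$ be $t$-periodic, and set $R=q\,r^{N+1}m!$. We may assume that $[v_0,v]$ has more than $N$ edges. Let $\sigma_1,\dots,\sigma_k$ be its successive subsegments with $N+1$ edges. By (b) there is $s_i$ of level $ql$, commensurable with $t$, which fixes a vertex of $\sigma_i$; we take $s_1=t^q$. Then $u_i=s_i^{r^{N+1}}$ fixes $\sigma_i$. The elements $u_i,u_{i+1}$ have the same level and fix a common segment with $N$ edges, so $u_i^{m!}=u_{i+1}^{m!}$ by (1). Thus $t^R=u_1^{m!}=u_k^{m!}$ fixes $v$. ∎

*Proof of Theorem 3.1.* We show that $q'=qR$ works. Let $X\in\partial\Gamma$ and $t\in M$. We may assume $t\notin\Gamma$.

• Suppose that $t$ is hyperbolic on $T$. If $T_X$ is its repelling end, $X$ is fixed. Otherwise $T_X$ lies in $T_e$ for some forward-pointing edge $e$ of the axis. Then $t^nX\in U_{t^ne}$, and these nested sets shrink to a point by Lemma 1.2.

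• Suppose that $t$ fixes a vertex. Replace it by $t^R$, so that all periodic vertices lie in its fixed subtree $S$. If $T_X$ meets $S$, then $t^{qn}X$ converges by (a). If $T_X$ is an end of $S$, then $X$ is fixed.

Otherwise $T_X$ lies in $T_e$, for an edge $e$ leaving $S$ at a vertex $v$. The edges $t^ne$ are distinct, so the diameter of $U_{t^ne}$ tends to $0$. Choose $s\in M_e$ with the same level as $t$, and $g\in\Gamma$ with $go\in T_e$. The elements $w_n=t^ns^{-n}\in\Gamma_v$ satisfy $w_ne=t^ne$. They are therefore distinct, and $U_{t^ne}$ contains both $w_ng$ and $t^nX$. By Lemma 2.1 the sequence $w_{qn}g$ converges. Hence so does $t^{qn}X$. ∎

## 4. The train track and the tree

Let $G,\mathcal F,\alpha,T,f,\lambda$ be as in Theorem 1.3, and let $M=G\rtimes_\alpha\langle t\rangle$. If $\lambda=1$, then $M$ acts on $T$, with $t$ acting as $f$.

### The invariant tree

Suppose $\lambda>1$. We recall the construction of [GJLL]. A *turn* is a pair of distinct directions at a point. It is *illegal* if some $f^n$ identifies them, and a segment is *legal* if it contains no illegal turn. The pseudo-distance
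$$d_\infty(x,y)=\lim_n\lambda^{-n}d(f^nx,f^ny)$$
defines an $\mathbb R$-tree. Let $\mathcal T$ be its completion and $\pi:T\to\mathcal T$ the natural map. This map is $1$-Lipschitz, and isometric on legal segments. The group $M$ acts on $\mathcal T$, with $t\pi=\pi f$. An element of level $l$ multiplies distances by $\lambda^l$, so it has a unique fixed point if $l\ne0$.

The map $f$ is a quasi-isometry, since an equivariant map representing $\alpha^{-1}$ is a coarse inverse. So there is $B$ such that $f([x,y])$ always lies in the $B$-neighbourhood of $[fx,fy]$. Summing a geometric series, we get $C=B/(\lambda-1)$ such that

$$\pi([x,y])\text{ lies in the }C\text{-neighbourhood of }[\pi x,\pi y].\tag{2}$$

*Arc stabilizers of $\mathcal T$ are trivial.* Indeed, suppose that $g$ fixes an arc. After shrinking the arc and applying a power of $t$, we may assume that it is the image of a legal segment $[x,y]$ of length $>2C$. By (2), a point $z\in[x,y]$ at distance $>C$ from both ends lies neither in $[x,gx]$ nor in $[y,gy]$. So $z=gz'$ with $z'\in[x,y]$. Then $\pi z'=\pi z$, whence $z'=z$. Thus $g$ fixes a nondegenerate segment of $T$, and $g=1$.

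The action of $G$ on $\mathcal T$ is cobounded and $\mathcal T$ is unbounded, so there is a nontrivial minimal subtree. It is $t$-invariant and coarsely dense, hence dense. A point outside it has trivial stabilizer and only one direction. The consequences of Theorem 1.4 therefore hold for $\mathcal T$.

### Roots

The following lemma will be used to check condition (b) of Theorem 3.1.

**Lemma 4.1.** *Let $z\in M\setminus G$ normalize subgroups $A$ and $A'$ of $G$. Assume either that $A,A'$ are distinct members of $\mathcal F$, or that $\mathcal F$ is empty and $A,A'$ are non-commuting cyclic groups. Then $z$ is commensurable with an element of level $((6\kappa)!)^\kappa$.*

*Proof.* We use induction on $\kappa$.

Suppose $\lambda=1$. Each of $A,A'$ has a unique fixed point or an axis in $T$, and $z$ preserves these two sets. If they are distinct, $z$ is elliptic and $z^2$ fixes an oriented edge. The stabilizer of this edge in $M$ is infinite cyclic, generated by an element of level at most $6\kappa$, and we are done. The two sets cannot be the same line, since the stabilizer of a line is cyclic when $G$ is free. So we may assume that $A,A'$ and $z$ fix a common point $Q$.

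If $\lambda>1$, such a point exists in $\mathcal T$. Indeed $A$ and $A'$ are elliptic, because $z$ multiplies translation lengths by a factor other than $1$. Their unique fixed points are fixed by $z$, so they coincide.

In both cases $G_Q$ has Kurosh rank less than $\kappa$. Its orbit being one of at most $2\kappa$ orbits permuted by $t$, the point $Q$ has stabilizer $M_Q=G_Q\rtimes\langle t'\rangle$, with $t'$ of level at most $2\kappa$. We apply the induction hypothesis to $M_Q$. ∎

## 5. Geometry on the train track

We keep the notation of Section 4, with $\lambda>1$. The aim is Proposition 5.4, a contraction property for segments whose image in $\mathcal T$ is small.

### Shortcuts

A *V-segment* is a segment $[x,y]\subset T$ with exactly one illegal turn, such that $\pi x=\pi y$ and $f^nx\ne f^ny$ for all $n$. These play the role of indivisible Nielsen paths. The two legal *legs* of a V-segment have the same image in $\mathcal T$, and length at most $C$ by (2). If $[x,y]$ is a V-segment, so is $[fx,fy]$.

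**Lemma 5.1.** *There are finitely many $G$-orbits of V-segments.*

*Proof.* Say that directions $\xi,\xi'$ at points $a,a'$ of $T$ *match* if they have the same image in $\mathcal T$. If $(\xi,\xi')$ and $(g\xi,g'\xi')$ both match, with $g\in G_a$ and $g'\in G_{a'}$, then $g=g'$ because arc stabilizers are trivial. So there are finitely many matching pairs at $(a,a')$ up to the action of $G_a\cap G_{a'}$. This group is trivial if $a\neq a'$.

Up to translation there are thus finitely many choices for the illegal turn of a V-segment. Now follow both legs at unit speed. Each time one of them reaches a vertex, there are finitely many ways to continue. The legs have bounded length, so they are carried by one of finitely many pairs of edge paths.

Two V-segments carried by the same pair are nested. If their legs differ in length by $\varepsilon$, the $n$-th image of the longer one has legs of length at least $\lambda^n\varepsilon$. Hence $\varepsilon=0$. ∎

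We subdivide $T$ at the endpoints of V-segments; $f$ still sends vertices to vertices. Let $K$ be the graph obtained from $T$ by identifying the two endpoints of every V-segment. This is a variant of the train track with shortcut of [LL, §6], an idea due to Lustig. Let $\hat d$ be the path metric of $K$, also viewed as a pseudo-distance on $T$. The maps $f$ and $\pi$ descend to $K$, and
$$d_\infty\le\hat d\le d,\qquad \hat d(fx,fy)\le\lambda\,\hat d(x,y).$$
An edge path in $K$ between vertices $x,y$ of $T$ gives a path in $T$ made of the same edges and of V-segments. That path covers $[x,y]$, so

$$\text{every point of }[x,y]\text{ is within }\hat d\text{-distance }C\text{ of any edge path from }x\text{ to }y\text{ in }K.\tag{3}$$

### Straightening

A pair $(x,y)$ is *straight* if $\hat d(x,y)=d_\infty(x,y)$. The image of a straight pair under $f$ is straight. The next lemma is the analogue of [BFH, Lemma 4.2.6].

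**Lemma 5.2.** *For any vertices $x,y$, the pair $(f^nx,f^ny)$ is straight for $n$ large.*

*Proof.* We may assume that no segment $\sigma_n=[f^nx,f^ny]$ is degenerate. The segment $\sigma_{n+1}$ is a concatenation, in order, of possibly degenerate subsegments of the images of the maximal legal pieces of $\sigma_n$. So the number of pieces does not increase. Replacing $x,y$ by images, we assume that it is constant. The pieces $\gamma_1^n,\dots,\gamma_k^n$ of $\sigma_n$ then satisfy $\gamma_i^{n+1}\subset f(\gamma^n_i)$.

For each $i$, the segments $\{z\in\gamma_i^0:f^nz\in\gamma_i^n\}$ are nested and have length $\lambda^{-n}|\gamma_i^n|$. Let $[a_i,b_i]$ be their intersection, oriented from $x$ to $y$. We get
$$a_1=x,\qquad b_k=y,\qquad d_\infty(x,y)=\sum_i d(a_i,b_i),\qquad \pi b_i=\pi a_{i+1}.$$
The segment $[b_i,a_{i+1}]$ has at most one illegal turn. Either it is a V-segment, or some $f^n$ identifies its endpoints. In both cases $\hat d(f^nb_i,f^na_{i+1})=0$ for $n$ large. For such $n$ we have $\hat d(f^nx,f^ny)\le\lambda^n\sum_i d(a_i,b_i)=d_\infty(f^nx,f^ny)$. ∎

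Although $K$ need not be locally finite, this lemma is uniform.

**Lemma 5.3.** *Given $L$, there is $p$ such that $(f^px,f^py)$ is straight for all vertices $x,y$ with $\hat d(x,y)\le L$.*

*Proof.* We prove the following by induction on $k$. *If $\mathcal B$ is a finite union of orbits of ordered pairs of vertices of $K$, there is $p$ such that $(f^px_0,f^px_k)$ is straight whenever $(x_{i-1},x_i)\in\mathcal B$ for $1\le i\le k$.* The lemma follows by taking for $\mathcal B$ the pairs of adjacent vertices.

By Lemma 5.2 we may replace $\mathcal B$ by its image under a power of $f$, and assume that all its pairs are straight. This settles the case $k=1$.

Call $(x,x',x'')$ a *fold* if $(x,x')$ and $(x',x'')$ lie in $\mathcal B$ and $[\pi x',\pi x]\cap[\pi x',\pi x'']$ is nondegenerate. Since arc stabilizers are trivial, the orbit of a fold is determined by the orbits of its two pairs. Adding to $\mathcal B$ the pairs $(x,x'')$ coming from folds therefore gives a finite union of orbits $\mathcal B'$.

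Now consider $x_0,\dots,x_k$. If $\pi x_{i-1}=\pi x_i$ for some $i$, then $x_{i-1}=x_i$ by straightness. In this case, or if $(x_{i-1},x_i,x_{i+1})$ is a fold, we delete $x_i$ and apply the induction hypothesis to $\mathcal B'$. Otherwise the points $\pi x_i$ lie in order on a segment of $\mathcal T$, and $(x_0,x_k)$ is already straight. ∎

### An inequality

**Proposition 5.4.** *Given $D>0$, there exist $p$ and $c$ with the following property. If $x,y$ are vertices and $\sigma\subset[f^px,f^py]$ is a segment with $\operatorname{diam}\pi(\sigma)\le2D$, then the $\hat d$-diameter of $\sigma$ is at most $\frac12\hat d(x,y)+c$.*

*Proof.* Let $c=2D+4C$. Let $L$ be the sum of $2c$ and the largest length of an edge, and let $p$ be given by Lemma 5.3. Cut a geodesic of $K$ from $x$ to $y$ at vertices $x_0,\dots,x_k$, into $k\le\hat d(x,y)/2c+1$ pieces of length at most $L$. Lift the $x_i$ to $T$, with $x_0=x$ and $x_k=y$. The segments $\sigma_i=[f^px_{i-1},f^px_i]$ cover $\sigma$.

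The endpoints of $\sigma_i$ form a straight pair, so $\hat d=d_\infty$ on a geodesic of $K$ joining them. By (3), we have $\hat d\le d_\infty+4C$ on $\sigma_i$. Thus $\sigma\cap\sigma_i$ has $\hat d$-diameter at most $c$, and $\sigma$ has $\hat d$-diameter at most $kc$. ∎

## 6. The exponential case

We now assume that $G=\Gamma$ is hyperbolic, still with $\lambda>1$. Let $Q\in\mathcal T$ be the fixed point of $t$, and $P$ its stabilizer in $\Gamma$. It is normalized by $t$, and finitely generated by Theorem 1.4. For a vertex $v$, either $\pi v=Q$ and $\Gamma_v\subset P$, or $\Gamma_v\cap P$ is trivial.

Fix a vertex $o$, and let $S\subset T$ be the convex hull of $Po$ and of the vertices in $\pi^{-1}(Q)$. These vertices form finitely many $P$-orbits, so $S/P$ is finite. An end of $T$ belongs to $\partial P$ if and only if it is an end of $S$.

The group $P$ is quasiconvex. To see this, blow up each vertex $v$ of $T$ into a Cayley graph of $\Gamma_v$, to get a graph on which $\Gamma$ acts properly and cocompactly. A geodesic joining two points of a $P$-orbit lies over $S$. It crosses the Cayley graph of $\Gamma_v$ either with $\Gamma_v\subset P$, or at a vertex of finite valence in $S$ and then in bounded time. So it stays close to the orbit.

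For $y\in\mathcal T\setminus\{Q\}$, let $\operatorname{Sh}(y)=\{g\in\Gamma:y\in[Q,gQ]\}$. Let $\Omega$ be the set of $X\in\partial\Gamma$ such that some $\operatorname{Sh}(y)$ contains all elements of $\Gamma$ close enough to $X$. (In the notation of [LL], this means $Q(X)\ne Q$.) The set $\Omega$ is open and disjoint from $\partial P$. It is invariant under $P$ and $t$, because $s\operatorname{Sh}(y)s^{-1}=\operatorname{Sh}(sy)$ when $s$ fixes $Q$. Let
$$Z=\partial\Gamma\setminus(\Omega\cup\partial P).$$

**Theorem 6.1.**

1. *If $X\in\Omega$, there exist $1\le j\le2\kappa$ and $s\in Pt^j$ such that $s^nX$ converges to a point of $\Omega$.*
2. *The action of $P$ on $Z$ has finitely many orbits.*

### Points of $\Omega$

Let $D=C+d(Q,\pi o)$. By (2), if $x\in[go,ho]$ then $\pi x$ is within $D$ of $[gQ,hQ]$.

For $X\in\partial\Gamma$, let $\rho_X$ be the segment or ray from $o$ to the vertex or end $T_X$. Each $x\in\rho_X$ lies in $[o,go]$ for all $g$ near $X$. If $d(Q,\pi x)>D$, all these $g$ belong to $\operatorname{Sh}(y)$, where $y\in[Q,\pi x]$ is at distance $D$ from $\pi x$. Hence

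$$X\notin\Omega\ \Longrightarrow\ \pi(\rho_X)\text{ lies in the closed ball of radius }D\text{ about }Q.\tag{4}$$

If $X\in\partial\Gamma_v\setminus\Omega$, we may apply (4) to $t^nX\in\partial\Gamma_{f^nv}$. We find that $t^n\pi v$ stays bounded. So

$$\partial\Gamma_v\not\subset\Omega\ \Longrightarrow\ \pi v=Q.\tag{5}$$

In particular, $Z$ consists of ends of $T$.

*Proof of Theorem 6.1(1).* Choose $y$ such that $X$ lies in the closure of $\operatorname{Sh}(y)$. There are at most $2\kappa$ orbits of directions at $Q$, so some $s\in Pt^j$ with $1\le j\le2\kappa$ fixes the direction of $[Q,y]$. Moving $y$ towards $Q$, we may assume $y\in[Q,sy]$. The sets $\operatorname{Sh}(s^ny)$ are then nested, and $s^nX$ lies in the closure of the $n$-th one.

For $g,h\in\operatorname{Sh}(s^ny)$, the centre $x$ of the tripod $(o,go,ho)$ satisfies $d(Q,\pi x)\ge\lambda^{jn}d(Q,y)-D$. It follows that these sets shrink to an end $Y$ of $T$, and that $\pi(\rho_Y)$ is unbounded. Thus $s^nX\to Y$, and $Y\in\Omega$ by (4). ∎

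### Rays towards $Z$

For $X\in Z$, let $\eta_X\subset\rho_X$ be the ray to $X$ which meets $S$ only at its origin.

**Lemma 6.2.** *Every sequence in $Z$ has a subsequence $X_i$ such that suitable $P$-translates of the rays $\eta_{X_i}$ converge, edge by edge, to a ray $\eta_X$ with $X\in Z$.*

*Proof.* After translating and extracting, we may assume that the rays have the same origin $v$ and, if $\pi v=Q$, the same first edge.

Suppose that no subsequence converges edge by edge. Then infinitely many of the rays share an initial segment $[v,v']$, and leave $v'$ through distinct edges of a single $\Gamma_{v'}$-orbit. By Lemma 1.2(2), the $X_i$ accumulate at a point of $\partial\Gamma_{v'}$. This point is not in the open set $\Omega$, so $\pi v'=Q$ by (5). Hence $v'\in S$ and $v'=v$, which contradicts the choice of the first edge.

So a subsequence converges to a ray leaving $S$ at $v$. Its end is the limit of the $X_i$, and lies neither in $\Omega$ nor in $\partial P$. ∎

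**Lemma 6.3.** *For $X\in Z$, the ray $\eta_X$ has infinite $\hat d$-diameter.*

*Proof.* For a vertex $u$ of $K$, let $T(u)$ be the union of the V-segments whose endpoints project to $u$. Call these sets, and the edges of $T$, *tiles*. They are subtrees. By Lemma 5.1, each edge lies in finitely many tiles.

We claim that no $T(u)$ contains a subray of $\eta_X$. Otherwise $X$ is a limit of vertices $x_i$ projecting to $u$. Then $t^nX$ is the limit of the $f^nx_i$, all of which map to $t^n\pi u$. By (2) and (4), $d(Q,t^n\pi u)\le C+D$ for all $n$, so $\pi u=Q$. But then the $x_i$ lie in $S$, and $X\in\partial P$. This proves the claim.

We may therefore choose inductively infinitely many edges of $\eta_X$, no two of which lie in a common tile. If $\eta_X$ had finite $\hat d$-diameter, its initial segments would be covered by a bounded number of tiles, a contradiction. ∎

### The main argument

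*Proof of Theorem 6.1(2).* For distinct $X,X'\in Z$, let $\langle X,X'\rangle$ be the $\hat d$-diameter of $\eta_X\cap\eta_{X'}$, with value $0$ if the intersection is empty. If the intersection contains an edge, it is the bridge between $S$ and the line $(X,X')$. If not, that line meets $S$. In both cases there are vertices $x\in S$ and $y\in(X,X')$ with $\hat d(x,y)\le\langle X,X'\rangle$.

Let $p,c$ be given by Proposition 5.4. There is $c_1$, independent of $X,X'$, such that $f^px$ is within $c_1$ of $S$ and $f^py$ is within $c_1$ of the line $(t^pX,t^pX')$. This is because $S/P$ is finite, $\alpha(P)=P$, and $f^p$ is a quasi-isometry. So $\eta_{t^pX}\cap\eta_{t^pX'}$ lies in $[f^px,f^py]$, apart from two end segments of length at most $c_1$. Its image in $\mathcal T$ has diameter at most $2D$ by (4). With $c_2=c+2c_1$, we obtain

$$\langle t^pX,t^pX'\rangle\le\tfrac12\langle X,X'\rangle+c_2.\tag{6}$$

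By Lemmas 6.2 and 6.3, there is $R$ such that the first $R$ edges of every $\eta_X$ form a segment of $\hat d$-diameter greater than $2c_2+1$. By Lemma 6.2, these initial segments fall into a finite number $\nu$ of $P$-orbits.

Let $X_1,\dots,X_k\in Z$ lie in distinct $P$-orbits, and set
$$\Delta_n=\sup\{\langle t^{pn}X_i,\,g\,t^{pn}X_j\rangle: i\ne j,\ g\in P\}.$$
Given $i\neq j$, at most one $g$ sends the first edge of $\eta_{X_j}$ to that of $\eta_{X_i}$. So $\Delta_0$ is finite. Since $t$ normalizes $P$, inequality (6) gives $\Delta_{n+1}\le\frac12\Delta_n+c_2$. Thus $\Delta_n\le2c_2+1$ for $n$ large. The initial $R$-edge segments of the rays towards the points $t^{pn}X_i$ then lie in distinct $P$-orbits, and $k\le\nu$. ∎

## 7. Proof of Theorem I

By Corollary 2.2, it suffices to show that every hyperbolic group has AP.

### Free products

**Proposition 7.1.** *Let $\Gamma=A_1*\dots*A_k*F_r$ be the Grushko decomposition of a hyperbolic group. If every $A_i$ has AP, so does $\Gamma$.*

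*Proof.* All automorphisms preserve the set $\mathcal F$ of conjugates of the $A_i$. We use induction on $\kappa=k+r$, and may assume that $\kappa\ge2$ and $\Gamma$ is non-elementary. There are finitely many free products of fewer than $\kappa$ groups isomorphic to $\mathbb Z$ or to some $A_i$. By induction they all have $\mathrm{AP}_{q_0}$ for some $q_0$. Given $\alpha$, apply Theorem 1.3.

• If $\lambda=1$, we apply Theorem 3.1 to $\Gamma\rtimes\langle t^{(6\kappa)!}\rangle$, with $N=1$ and $q=q_0$. Condition (a) holds by Theorem 1.4. Condition (b) holds because edge stabilizers in this mapping torus are generated by elements of level $1$.

• If $\lambda>1$, then $P$ has $\mathrm{AP}_{q_0}$. By Theorem 6.1(1) and Corollary 2.3, the sequence $t^{(2\kappa)!\,q_0\,m!\,n}X$ converges for all $X\in\Omega\cup\partial P$. The remaining set $Z$ is countable by Theorem 6.1(2).

We have found a multiple $q_1$ of $q_0$, independent of $\alpha$, such that $\alpha^{q_1n}X$ converges for all but countably many $X$. It remains to treat $X\in Z$ when $\lambda>1$.

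By Theorem 6.1(2), $X$ is fixed by some $s\in Pt^j$ with $j\ge1$. By Corollary 2.3, the orbit of $X$ under some power of $t$ converges to a point of $\partial P$ or to $X$. In the first case the limit is periodic, hence fixed by $t^{q_0}$, and so $t^{q_1n}X$ converges.

In the second case $X$ is fixed by some $t^p$ with $p\ge1$. We have $\operatorname{Fix}\alpha^p\subset P$, because $Q$ is the only fixed point of $t^p$ in $\mathcal T$. By Lemma 1.1, a neighbourhood of $X$ is attracted to $X$ by $t^p$ or by $t^{-p}$. This neighbourhood is uncountable, so it contains a point $Y$ for which both $\alpha^{q_1n}Y$ and $\alpha^{-q_1n}Y$ converge. One of the two limits is $X$. Hence $X$ is fixed by $\alpha^{q_1}$. ∎

In particular free groups have AP. So do virtually free groups, since they have characteristic free subgroups of finite index.

### One-ended groups

**Proposition 7.2.** *One-ended hyperbolic groups have AP.*

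*Proof.* If $\partial\Gamma$ is a circle, $\Gamma$ is virtually a surface group [CJ, Ga], and this is the classical case covered by [LL, Theorem II].

Otherwise, let $T$ be the JSJ tree of [Bo]. It is minimal and $\operatorname{Aut}(\Gamma)$-invariant, with two-ended edge stabilizers. Each vertex group is two-ended, hanging Fuchsian (hence virtually free), or rigid. The automorphisms of $\Gamma$ fixing a rigid vertex $v$ have finite image in $\operatorname{Out}(\Gamma_v)$; see [Le, §5], which allows torsion and relies on [Pa, BF]. Let $k$ be a common multiple of the orders of these images. If $T$ is a point, every $\alpha^k$ is inner and we are done.

If not, replace $\alpha$ by a fixed power acting trivially on $T/\Gamma$. We check the hypotheses of Theorem 3.1, with $q$ independent of $\alpha$. Condition (a) holds for all three types of vertices by what precedes.

Let $z$ and $\sigma$ be as in (b). Since $\sigma$ has finite stabilizer, it has two consecutive edges $e,e'$ with $\Gamma_e\cap\Gamma_{e'}$ finite. Let $v$ be their common vertex. Replacing $z$ by a power, we may assume that it centralizes infinite cyclic groups $A\subset\Gamma_e$ and $A'\subset\Gamma_{e'}$, and has level $kl$ for some $l$. The group $\langle A,A'\rangle\subset\Gamma_v$ is non-elementary, so $v$ is rigid or Fuchsian.

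• If $v$ is rigid, some $s\in M_v$ of level $k$ centralizes $\Gamma_v$. The elements $z^ns^{-ln}$ lie in the centralizer of $\langle A,A'\rangle$ in $\Gamma$, which is finite. By (1), $z$ is commensurable with $s$.

• If $v$ is Fuchsian, fix a characteristic free subgroup $F\subset\Gamma_v$ of finite index, depending only on the orbit of $v$ up to isomorphism. Let $s\in M_v$ have level $1$. Some power of $z$ lies in the finite-index subgroup $F\rtimes\langle s\rangle$ of $M_v$. We apply Lemma 4.1 in that subgroup, to $A\cap F$ and $A'\cap F$. ∎

### Groups with torsion

Let $\mu(\Gamma)$ be the least order of a finite subgroup over which $\Gamma$ splits nontrivially, with $\mu(\Gamma)=\infty$ if there is none. Thus $\mu(\Gamma)\in\{1,\dots,m(\Gamma),\infty\}$. We prove that $\Gamma$ has AP by induction on $m(\Gamma)$ and, for given $m(\Gamma)$, by decreasing induction on $\mu=\mu(\Gamma)$.

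If $\mu=\infty$, then $\Gamma$ is finite or one-ended by Stallings' theorem, and Proposition 7.2 applies. If $\mu=1$, the Grushko factors satisfy $\mu(A_i)>1$, and Proposition 7.1 applies. Assume from now on that $1<\mu<\infty$.

By [Du], $\Gamma$ acts minimally on a tree with finite edge groups and finite or one-ended vertex groups. Collapse all edges whose stabilizer has order $>\mu$. We get a minimal tree $T$ whose edge stabilizers have order exactly $\mu$. Each $\Gamma_v$ is a graph of finite or one-ended groups with edge groups of order $>\mu$. It therefore fixes a point in every tree whose edge stabilizers have order $\le\mu$. Hence $\mu(\Gamma_v)>\mu$, and $T$ is not a point.

Let $V$ be the set of vertices with $|\Gamma_v|>\mu$, and $\mathcal E$ the set of edge stabilizers. The groups $\Gamma_v$, for $v\in V$, are the maximal subgroups of order $>\mu$ which are elliptic in all $\Gamma$-trees with edge stabilizers of order $\le\mu$. So every automorphism $\alpha$ permutes them, and we get an action of $\operatorname{Aut}(\Gamma)$ on $V$. The other vertex groups being finite, there is an $\alpha$-equivariant map $T\to T$ sending edges to segments. It is onto by minimality. Each edge $e'$ thus lies in the image of some edge $e$, and $\alpha(\Gamma_e)=\Gamma_{e'}$. So $\operatorname{Aut}(\Gamma)$ also permutes $\mathcal E$.

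For $E\in\mathcal E$, let $T^E$ be its fixed subtree. Every edge lies in exactly one $T^E$, and two of these subtrees share at most one point, which belongs to $V$. Joining $v\in V$ to $E\in\mathcal E$ when $E\subset\Gamma_v$ therefore defines an $\operatorname{Aut}(\Gamma)$-invariant tree $T_c$. It is a tree of cylinders in the sense of [GL], up to terminal edges.

The stabilizer $\Gamma_E$ of the vertex $E$ is the normalizer of $E$. It contains the centralizer with finite index, so it is quasiconvex. The edge stabilizers $\Gamma_v\cap\Gamma_E$ of $T_c$ are then quasiconvex as well. By induction, the groups $\Gamma_v$ have AP. So do the groups $\Gamma_E/E$, because $m(\Gamma_E/E)<m(\Gamma)$. Note that $\Gamma_E/E$ and $\Gamma_E$ have the same boundary.

If $\Gamma$ fixes a vertex of $T_c$, then some $E$ is normal. It acts trivially on $T$, so $\mathcal E=\{E\}$ and $E$ is characteristic. In this case $\Gamma$ inherits AP from $\Gamma/E$.

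Otherwise we apply Theorem 3.1 to the minimal subtree of $T_c$, taking $N\ge3$ and replacing $\alpha$ by a fixed power as before. Condition (a) has just been checked. In condition (b), the segment $\sigma$ contains three consecutive vertices $v,E,v'$.

The group $G=\Gamma_E/E$ acts on $T^E$ with trivial edge stabilizers and finite quotient. Its nontrivial vertex stabilizers are the nontrivial groups $G_u=(\Gamma_u\cap\Gamma_E)/E$ with $u\in V\cap T^E$. They form a family $\mathcal F$ as in §1.d, preserved by the mapping torus $M_E/E$ of $G$.

• If $G_v$ or $G_{v'}$ is trivial, some edge of $\sigma$ has finite stabilizer in $\Gamma$. By (1), $z$ is commensurable with any element of level $1$ fixing that edge.

• If not, $z$ normalizes two distinct members of $\mathcal F$. By Lemma 4.1, there is $s\in M_E$ whose level depends only on $(G,\mathcal F)$, and whose image in $M_E/E$ is commensurable with that of $z$. Since $E$ is finite, $s$ and $z$ are commensurable by (1).

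As $\mathcal E$ consists of finitely many conjugacy classes, (b) holds with $q$ independent of $\alpha$. This completes the proof of Theorem I. ∎

## 8. An example and questions

### Proof of Theorem II

The example plays two linear twists against each other, in the spirit of Hilion's parabolic orbits [Hi]. On the free group with basis $u,v,b,d$, define
$$\beta:\quad u\mapsto u,\qquad v\mapsto v,\qquad b\mapsto u^{-2}bv,\qquad d\mapsto bd,$$
and let $\alpha(g)=u\beta(g)u^{-1}$. On the boundary, $\alpha^n(Y)=u^n\beta^n(Y)$.

We have $\beta^n(b)=u^{-2n}bv^n$ for all $n\in\mathbb Z$. For $n\ge1$,
$$\beta^n(d)=\beta^{n-1}(b)\cdots\beta(b)\,b\,d,\qquad \beta^{-n}(d)=\beta^{-n}(b)^{-1}\cdots\beta^{-1}(b)^{-1}d .$$
No letter $b^{\pm1}$ cancels in these products. So $\beta^n(d)$ begins with $u^{-2(n-1)}b$, and $\beta^{-n}(d)$ begins with $v^nb^{-1}$.

Let $X=v^{\infty}$. Then $\alpha^n(X)=u^nv^\infty$, so $X$ is not periodic and its orbit tends to $u^{+\infty}$. The points $X_k=\beta^{-k}(d)u^\infty$ converge to $X$. But for $n>k$, the word $\alpha^n(X_k)=u^n\beta^{n-k}(d)u^\infty$ begins with $u^{2k+2-n}b$. So the orbit of every $X_k$ tends to $u^{-\infty}$. ∎

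### Questions

The proof makes no attempt to optimize $q$. Can it be bounded in terms of the number of generators of $\Gamma$ and $m(\Gamma)$ alone?

Sections 4 and 5 apply to arbitrary finitely generated free products. Does the analogue of Theorem I hold on the Bowditch boundary of a group which is hyperbolic relative to virtually polycyclic subgroups?
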